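\documentclass{amsart}
\usepackage{amsfonts, amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
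\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title{Coordinate rings of quiver cycles of Dynkin type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a finite quiver $Q=(Q_0,Q_1)$ and, for each vertex $i$, a complex
vector space $E_i$ of dimension $e_i$. The group
$\bG=\prod_i \GL(E_i)$ acts by change of basis on the space
$V=\bigoplus_{a\in Q_1}\Hom(E_{t(a)},E_{h(a)})$ of representations.
Let $\Omega\subset V$ be the closure of the orbit of a representation
$M$. The irreducible representations of $\bG$ are the products
$\bS_\mu E=\bigotimes_i \bS_{\mu^i}E_i$, where each
$\mu^i=(\mu^i_1\geq\dots\geq\mu^i_{e_i})$ is a sequence of integers.
We define the {\em multiplicities\/} $m_\mu(\Omega)$ by
\[ \C[\Omega]\ \cong\ \bigoplus_\mu\,
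   \bigl(\bS_\mu E^\vee\bigr)^{\oplus m_\mu(\Omega)} . \]
Since scalars act trivially on $V$, we have $m_\mu(\Omega)=0$ unless
the sum $|\mu|$ of all entries of $\mu$ is zero.

When $Q$ is a Dynkin quiver, the multiplicities carry the same
information as the equivariant Grothendieck class $[\cO_\Omega]$,
because this class is the character of $\C[\Omega]$ multiplied by
$\sum_j(-1)^j[\ext^jV^\vee]$. Buch \cite{buch} gave a formula for
$[\cO_\Omega]$ under the assumption that $\Omega$ has rational
singularities. He also conjectured that the class has positivity
properties, and suggested that they should have a geometric source.
His formula expresses the multiplicities as alternating sums. A
combinatorial rule for them in type A was recently found by Cavey,
Hardt, and Yong \cite{chy}.

In this paper we show that, in every Dynkin type, each multiplicity is
the number of solutions of a Schubert problem. The Grothendieck class
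of $\Omega$ can therefore be read off, coefficient by coefficient,
from the {\em cohomology\/} classes of certain other varieties. We
deduce that the multiplicities of every orbit closure share the basic
properties of Littlewood--Richardson coefficients, including
saturation.

Our arguments allow relations. Let $A=\C Q/\mathfrak a$, where
$\mathfrak a$ is an admissible ideal, and assume that $M$ is an
$A$-module. All modules have finite dimension. We say that $A$ has
{\em finite type\/} if it has finitely many indecomposable modules up
to isomorphism. The main examples are the path algebras of Dynkin
quivers of types A, D, and E.

Choose integers $n_i\geq0$, and let $I$ be the injective $A$-module
whose socle has dimension vector $(n_i)$. For any $A$-module $C$ there
is a natural isomorphism
\begin{equation}\label{E:inj}
 \Hom_A(C,I)=\bigoplus_i \Hom(C_i,\C^{n_i}) .
\end{equation}
Put $N=M\oplus I$ and $\Gr=\prod_i\Gr(e_i,N_i)$, and let $\cS_i$ be
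the tautological subbundles on $\Gr$. The graph of a homomorphism
$M\to I$ is a point of $\Gr$. Let $Z\subset\Gr$ be the closure of the
set of all such graphs. It is a compactification of the vector space
$\Hom_A(M,I)$, of dimension $D=\sum_i n_ie_i$.

\begin{thm}\label{T:main}
Assume that $A$ has finite type and that $|\mu|=0$. Choose the
integers $n_i$ so that all the numbers
\begin{equation}\label{E:lambda}
 \lambda^i_j=n_i-\mu^i_{e_i+1-j}
\end{equation}
are non-negative. Then
\[ m_\mu(\Omega)\ =\ \int_Z\ \prod_i s_{\lambda^i}(\cS_i^\vee) . \]
In other words, $m_\mu(\Omega)$ is the number of homomorphisms
$M\to I$ whose graph satisfies, at every vertex $i$, the Schubert
condition $\lambda^i$ relative to a general flag in $N_i$.
\end{thm}

The proof attaches a determinant to each solution and shows that these
determinants form a basis of the multiplicity space.

To state the second result, let $F$ consist of a complete flag
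$F_{i,1}\subset\dots\subset F_{i,e_i}=E_i$ at each vertex. For a
submodule $K\subset M$ define
\[ \mu(K,F)=\sum_i\sum_{j=1}^{e_i}\mu^i_{e_i+1-j}\,
 \dim\frac{K_i\cap F_{i,j}}{K_i\cap F_{i,j-1}} . \]

\begin{thm}\label{T:sat}
Assume that $A$ has finite type and that $|\mu|=0$.

{\rm(a)} We have $m_\mu(\Omega)\neq0$ if and only if, for general $F$,
every submodule $K\subset M$ satisfies $\mu(K,F)\geq0$.

{\rm(b)} If $m_{k\mu}(\Omega)\neq0$ for some $k\geq1$, then
$m_\mu(\Omega)\neq0$.

{\rm(c)} If $m_\mu(\Omega)=1$, then $m_{k\mu}(\Omega)=1$ for all
$k\geq1$.

{\rm(d)} If $m_\mu(\Omega)\neq0$, then $m_{k\mu}(\Omega)$ is a
polynomial function of $k\geq0$.
\end{thm}

Thus the representations that occur in $\C[\Omega]$ are indexed by all
the lattice points of an explicit polyhedral cone. For the dense orbit
of the quiver $1\to2\leftarrow3$, the multiplicities are
Littlewood--Richardson coefficients. In that case (b) is the
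saturation theorem of Knutson and Tao \cite{kt}, (c) is the conjecture
of Fulton proved in \cite{ktw}, and (d) was proved in \cite{dw2}.
Theorem~\ref{T:main} and Theorem~\ref{T:sat}(b) can both fail if $A$
does not have finite type.

Neither theorem assumes anything about the singularities of $\Omega$.
In fact, our upper bound for the multiplicities applies to all the
cohomology groups of a resolution, and this gives the following
by-product.

\begin{cor}\label{C:rat}
If $A$ has finite type, then $\Omega$ is normal and has rational
singularities. In particular, the formula for quiver coefficients in
\cite[Cor.~6.2]{buch} holds for every complex orbit closure of Dynkin
type.
\end{cor}

For quivers of types A and D this is due to Bobi\'nski and Zwara
\cite{bz1,bz2}, see also \cite{lm}. In type E, Zwara proved that orbit
closures are unibranch and regular in codimension two \cite{z1,z2},
and L\H{o}rincz and Weyman \cite{lw} treated the orbit closures that
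have a one-step resolution.

The closest precedent for Theorem~\ref{T:main} is the theorem of
Derksen, Schofield, and Weyman \cite{dsw}, which equates the number of
subrepresentations of a {\em general\/} representation with the
dimension of a space of semi-invariants on a {\em full\/}
representation space. Flags of subrepresentations of a general
representation are studied by Fei \cite{fei}. Our proofs use several
known ideas. The linear independence of the determinants attached to
the solutions is an argument of Belkale \cite{b1} and \cite{dsw}. The
resolutions come from Cerulli Irelli, Feigin, and Reineke \cite{cfr}
and Crawley-Boevey and Sauter \cite{cbs}, see also \cite{z1,ps}.
Koszul resolutions of the diagonal of a Grassmannian go back to
Kapranov \cite{kap}, and the analogous description of the diagonal of
a quiver Grassmannian is used in \cite{cefr}. The inequalities in
Theorem~\ref{T:sat}(a) are a form of King's stability \cite{king}, and
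the induction that proves them sufficient follows Schofield
\cite{sch}, as in \cite{dw1,b2}. Part (c) uses the ramification
argument of \cite{b3,bkr}. The new points are the use of the
non-general module $M\oplus I$, and the comparison of two Koszul
complexes that bounds the multiplicities from above.

Our formula is positive and geometric, but it is not a tableau rule.
A counting rule for the Schubert structure constants of flag varieties
has recently appeared \cite{weight}, and we do not know whether the
numbers in Theorem~\ref{T:main} can be reduced to such constants. We
work only in characteristic zero, and we do not discuss the signs of
quiver coefficients.

Section~\ref{S:schur} collects the facts about Grassmannians that we
need. In section~\ref{S:mult} we construct covariants and prove that
the Schubert count is a lower bound for the multiplicity. The
resolutions are built in section~\ref{S:res}. They are used in
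section~\ref{S:formula} to prove the upper bound, and with it
Theorem~\ref{T:main} and Corollary~\ref{C:rat}. Theorem~\ref{T:sat} is
proved in section~\ref{S:sat}, and section~\ref{S:ex} contains
examples.

\section{Schur functors and Schubert classes}\label{S:schur}

Let $U=(U_i)$ and $W=(W_i)$ be collections of vector spaces of
dimensions $e_i$ and $q_i$. We write
$\Hom(U,W)=\bigoplus_i\Hom(U_i,W_i)$. A {\em flag\/} in $U$ means a
complete flag in each $U_i$, and $\Fl(U)$ is the variety of flags in
$U$. The letters $\lambda$ and $\nu$ denote sequences of partitions,
the $i$-th of which has $e_i$ parts, zeros allowed. The sequence of
conjugate partitions is written $\lambda'$. We say that $\lambda$
{\em fits\/} if $\lambda^i_j\leq q_i$ for all $i$ and $j$. The Cauchy
formula states that
\begin{equation}\label{E:cauchy}
 \ext^d\Hom(U,W)^\vee=\bigoplus_{|\nu|=d}
 \bS_\nu U\otimes\bS_{\nu'}W^\vee ,
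\end{equation}
where the sum is over all $\nu$ that fit.

Assume that $\lambda$ fits. For $F\in\Fl(U)$ and $G\in\Fl(W)$, the
subspace
\[ T_\lambda(F,G)=\{\phi\in\Hom(U,W)\mid
   \phi(F_{i,j})\subset G_{i,\,q_i-\lambda^i_j}
   \text{ for all } i,j\} \]
has codimension $|\lambda|$. In adapted bases, its annihilator is
spanned by the matrix coordinates in the Young diagrams $\lambda^i$.
The wedge of these coordinates is a highest weight vector of weight
$(\lambda,\lambda')$. Hence
\begin{equation}\label{E:alphabeta}
 \ext^{|\lambda|}\,T_\lambda(F,G)^\perp=\C\;\alpha(F)\otimes\beta(G)
 \ \subset\ \bS_\lambda U\otimes\bS_{\lambda'}W^\vee ,
\end{equation}
where $\alpha(F)$ and $\beta(G)$ span the lines preserved by the
stabilizers of $F$ and $G$.

Now let $\dim N_i=e_i+q_i$ and $\Gr=\prod_i\Gr(e_i,N_i)$, with
tautological sequences $0\to\cS_i\to N_i\to\cQ_i\to0$. A flag
$F\in\Fl(N)$ defines the Schubert variety
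\[ X_\lambda(F)=\{S\in\Gr\mid
 \dim(S_i\cap F_{i,\,q_i+j-\lambda^i_j})\geq j
 \text{ for all } i,j\} . \]
Its class is $s_\lambda=\prod_i s_{\lambda^i}(\cS_i^\vee)$. If
$\lambda$ does not fit, then $s_\lambda=0$. Let $X^\circ_\lambda(F)$
be the open cell, and write $F_S$ and $F_{N/S}$ for the flags that $F$
induces in $S$ and $N/S$. The tangent space to $X^\circ_\lambda(F)$ at
$S$ consists of the maps $S\to N/S$ that send each $S_i\cap F_{i,k}$
into the image of $F_{i,k}$. It is equal to $T_\lambda(F_S,F_{N/S})$.

\begin{lemma}\label{L:bott}
Let $\lambda$ be arbitrary and assume that $\nu$ fits. The bundle
$\bS_\lambda\cS\otimes\bS_{\nu'}\cQ^\vee$ on $\Gr$ has no cohomology
unless $\nu^i\subset\lambda^i$ for all $i$. If $\nu=\lambda$, then its
cohomology is one-dimensional and lies in degree $|\lambda|$.
\end{lemma}
\begin{proof}
By the K\"unneth formula we may assume that there is one vertex.
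According to Bott's theorem \cite[Cor.~4.1.9]{weyman}, the cohomology
is zero unless the integers $k-1-\nu'_k$ for $1\leq k\leq q$ and
$\lambda_j-j$ for $1\leq j\leq e$ are all distinct. The former make up
the complement of $\{\nu_j-j\}$ in the interval $[-e,q-1]$. So each
$\lambda_j-j$ must lie in $\{\nu_1-1,\dots,\nu_e-e\}\cup[q,\infty)$.
The $e$ smallest elements of this set are the numbers $\nu_j-j$, which
gives $\lambda_j\geq\nu_j$. If $\nu=\lambda$, then the integers fill
the interval, and the inversions correspond to the boxes of $\lambda$.
Bott's theorem then gives the trivial representation in degree
$|\lambda|$.
\end{proof}

Fix $\lambda$ with $|\lambda|=D$, and set
\[ \cV=\bS_\lambda\cS^\vee ,\qquad \cW=\bS_{\lambda'}\cQ^\vee . \]
If $\lambda$ fits, let $\epsilon$ be a generator of
$H^D(\Gr,\cV^\vee\otimes\cW)$. Otherwise $\cW=0$, and we put
$\epsilon=0$. We often omit pullbacks of bundles and classes from the
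notation.

\begin{lemma}\label{L:rank}
Let $p:Y\to\Gr$ be a morphism from a non-singular projective variety
of dimension $D$, and let $L$ be a line bundle on $Y$. Then the cup
product
\[ \epsilon: H^0(Y,\cV\otimes L)\to H^D(Y,\cW\otimes L) \]
has rank at most $\int_Yp^*s_\lambda$.
\end{lemma}
\begin{proof}
We may assume that $\lambda$ fits. Let $X=X_\lambda(F)$ for a general
flag $F$. We use the fundamental class of $X$ in
$H^D_X(\Gr,\ext^DT^\vee_{\Gr})$, see \cite[\S3.1]{cr}. Near a smooth
point of $X$ with local equations $z_1,\dots,z_D$, this class is given
up to sign by the generalized fraction
\[ \left[\begin{matrix} dz_1\wedge\dots\wedge dz_D\\
   z_1,\dots,z_D\end{matrix}\right] . \]
Such a fraction depends on its numerator only modulo
$(z_1,\dots,z_D)$. The class is determined by its restriction to the
complement of $X\smallsetminus X^\circ$, since this closed set has
codimension greater than $D$. By (\ref{E:alphabeta}), the class
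therefore has coefficients in the summand $\cV^\vee\otimes\cW$ of
$\ext^DT^\vee_{\Gr}$. Its image in cohomology without supports is the
Hodge class of $X$, which is non-zero. So we may take this image to be
$\epsilon$.

By Kleiman's theorem \cite{kleiman}, $p^{-1}(X)$ consists of
$\int_Yp^*s_\lambda$ reduced points, all of which map to $X^\circ$. At
each such point $y$, the functions $p^*z_1,\dots,p^*z_D$ generate the
maximal ideal, and $dz_1\wedge\dots\wedge dz_D$ has the form
$\alpha_y\otimes\beta_y$. For $f\in H^0(Y,\cV\otimes L)$, the product
of $\epsilon$ and $f$ is the image of an element of
$\bigoplus_yH^D_y(Y,\cW\otimes L)$. The component at $y$ is a fraction
with denominators $p^*z_1,\dots,p^*z_D$, whose numerator has the value
$\langle f(y),\alpha_y\rangle\,\beta_y$ at $y$. The product is
therefore zero whenever $\langle f(y),\alpha_y\rangle=0$ for all $y$.
This is one linear condition for each point.
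\end{proof}

\section{Multiplicities}\label{S:mult}

In this section $A$ need not have finite type. A {\em covariant of
type $\mu$} is a $\bG$-equivariant morphism $f:\Omega\to\bS_\mu E$.
The covariants of type $\mu$ form a vector space of dimension
$m_\mu(\Omega)$. If a module $S$ is isomorphic to a point of $\Omega$,
then $f$ has a well defined value $f(S)\in\bS_\mu S$.

Assume that $|\mu|=0$, define $\lambda$ by (\ref{E:lambda}), and set
$q_i=\dim I_i$. Then $|\lambda|=D$ and
\begin{equation}\label{E:twist}
 \bS_\mu E=\bS_\lambda E^\vee\otimes\bigotimes_i(\det E_i)^{n_i} .
\end{equation}
For $M'\in\Omega$, the isomorphism (\ref{E:inj}) gives an injective
linear map
\[ \gamma(M'):\ \bigoplus_i\Hom(E_i,\C^{n_i})=\Hom_A(M',I)
   \ \subset\ \Hom(E,I) . \]
It is obtained by composing linear forms with the maps of $M'$ along
paths of $Q$, so it depends polynomially and equivariantly on $M'$.
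Its top exterior power is an element of
$\ext^D\Hom(E,I)\otimes\bigotimes_i(\det E_i)^{n_i}$.

Suppose that $\lambda$ fits, and let $G\in\Fl(I)$. We project this
element to the summand indexed by $\lambda$ in the dual of
(\ref{E:cauchy}), and then contract it with $\beta(G)$. By
(\ref{E:twist}), the result is a covariant $f_G$ of type $\mu$. For a
module $S\cong M$ and a flag $F\in\Fl(S)$, equation
(\ref{E:alphabeta}) shows that $\langle f_G(S),\alpha(F)\rangle$ is,
up to a non-zero factor, the determinant of the map
$\Hom_A(S,I)\to\Hom(S,I)/T_\lambda(F,G)$. Thus
\begin{equation}\label{E:det}
 \langle f_G(S),\alpha(F)\rangle\neq0
 \iff \Hom_A(S,I)\cap T_\lambda(F,G)=0 .
\end{equation}

\begin{prop}\label{P:lower}
We have $m_\mu(\Omega)\geq\int_Zs_\lambda$. If this integral is
non-zero, then $\Hom_A(M,I)\cap T_\lambda(F,G)=0$ for general
$(F,G)\in\Fl(M)\times\Fl(I)$.
\end{prop}
\begin{proof}
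We may assume that $c=\int_Zs_\lambda$ is positive. Let $H\in\Fl(N)$
be general. By Kleiman's theorem, $Z$ meets $X_\lambda(H)$
transversally in $c$ points $S^1,\dots,S^c$, each of which is a graph
and lies in the open cell. Each $S^k$ is a submodule isomorphic to
$M$, and the inclusion $I\subset N$ identifies $N/S^k$ with $I$. Let
$F^k\in\Fl(S^k)$ and $G^k\in\Fl(I)$ be the flags that $H$ induces in
$S^k$ and $N/S^k$.

The tangent space to $Z$ at $S^k$ is $\Hom_A(S^k,I)$, so
transversality says that
$\Hom_A(S^k,I)\cap T_\lambda(F^k,G^k)=0$. This is an open condition on
the two flags, which proves the second statement. For $l\neq k$, the
composition $S^l\subset N\to N/S^k=I$ is a non-zero element of
$\Hom_A(S^l,I)\cap T_\lambda(F^l,G^k)$. By (\ref{E:det}), the value
$\langle f_{G^k}(S^l),\alpha(F^l)\rangle$ is non-zero exactly when
$k=l$. The covariants $f_{G^1},\dots,f_{G^c}$ are therefore linearly
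independent.
\end{proof}

\section{Resolution of singularities}\label{S:res}

From here until the end of section~\ref{S:sat}, the algebra $A$ has
finite type.

\subsection{An auxiliary algebra}

The next lemma is a version of the constructions in \cite{cfr,cbs,ps}.
We include a proof, since it is short.

Let $\cP$ be the category whose objects are the pairs $(K,J)$, where
$J$ is an injective $A$-module and $K\subset J$ is a submodule, and
whose morphisms are given by
\[ \Hom_\cP\bigl((K,J),(K',J')\bigr)=
 \{g\in\Hom_A(J,J')\mid g(K)\subset K'\}\big/\Hom_A(J,K') . \]
Every object is a direct sum of pairs $(0,J)$ with $J$ indecomposable,
and pairs $(K,J)$ in which $K$ is indecomposable and $J$ is its
injective hull. There are finitely many such pairs. The contravariant
linear functors from $\cP$ to finite dimensional vector spaces are
therefore the modules over a finite dimensional algebra $B$.

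The pairs $(0,J)$ form a full subcategory, equivalent to the category
of injective $A$-modules. The contravariant functors on this
subcategory are the functors $\Hom_A(C,-)^\vee$ for $A$-modules $C$.
So each $B$-module $U$ restricts to an $A$-module $U|_Q$, and this
restriction is exact. We denote the vertex spaces of $U|_Q$ by $U_i$.

For an $A$-module $C$, define a covariant functor on $\cP$ by
\[ h_C(K,J)=\Hom_A(C,J)/\Hom_A(C,K) , \]
and let $\wh C=h_C^\vee$ be the dual $B$-module. Then $C\mapsto\wh C$
is an additive functor, and $\wh C|_Q=C$.

\begin{lemma}\label{L:B}
Let $C$, $C'$, and $J$ be $A$-modules, with $J$ injective.

{\rm(a)} We have $\Hom_B(U,\wh J)=\Hom_A(U|_Q,J)$ for every $B$-module
$U$.

{\rm(b)} An inclusion $C\subset J$ induces an inclusion
$\wh C\subset\wh J$.

{\rm(c)} We have $\Hom_B(\wh C',\wh C)=\Hom_A(C',C)$ and
$\Ext^1_B(\wh C',\wh C)=0$.

{\rm(d)} We have $\Ext^1_B(U,\wh C/U')=0$ for all submodules
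$U,U'\subset\wh C$.
\end{lemma}
\begin{proof}
The functor $h_J$ is represented by $(0,J)$, so (a) is Yoneda's lemma.
For $C\subset J$, restriction of homomorphisms to $C$ gives an exact
sequence
\begin{equation}\label{E:pres}
 0\to\Hom_\cP((C,J),-)\to h_J\to h_C\to0 .
\end{equation}
This proves (b). The sequence is a projective resolution of $h_C$, so
$\wh C$ has injective dimension at most one. If we apply
$\Hom(-,h_{C'})$ to this resolution, we obtain the surjection
$\Hom_A(C',J)\to\Hom_A(C',J)/\Hom_A(C',C)$. This proves (c).

Any covariant functor $\Phi$ is the cokernel of a map
$\Hom_\cP(P',-)\to\Hom_\cP(P,-)$, induced by a morphism $g$ from
$P=(K,J)$ to $P'=(K',J')$. By the definition of morphisms in $\cP$,
the kernel of this map is $\Hom_\cP(P'',-)$, where
$P''=(K'+g(J),J')$. Hence $B$ has global dimension at most two.
Moreover, $\Ext^2(\Phi,h_C)$ is the cokernel of
$h_C(P')\to h_C(P'')$. This cokernel is zero, because both spaces are
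quotients of $\Hom_A(C,J')$. It follows that $\wh C$ has projective
dimension at most one. Since the global dimension is at most two, the
same holds for each submodule $U\subset\wh C$.

The bound on the projective dimension of $U$ shows that
$\Ext^1_B(U,\wh C/U')$ is a quotient of $\Ext^1_B(U,\wh C)$. The bound
on the injective dimension of $\wh C$ shows that the latter is a
quotient of $\Ext^1_B(\wh C,\wh C)=0$. This proves (d).
\end{proof}

The submodules of $\wh C$ form a projective scheme. Its tangent space
at $U$ is $\Hom_B(U,\wh C/U)$, and the obstructions to deforming $U$
lie in $\Ext^1_B(U,\wh C/U)$. By part (d), this scheme is
non-singular.

\subsection{The resolution of $Z$}

Let $Y$ be the connected component of the scheme of submodules of
$\wh N=\wh M\oplus\wh I$ that contains $\wh M$. Restriction to $Q$
gives a morphism $p:Y\to\Gr$. The submodules complementary to $\wh I$
form an open subset of $Y$, isomorphic to
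$\Hom_B(\wh M,\wh I)=\Hom_A(M,I)$. Thus $Y$ is a non-singular rational
projective variety of dimension $D$, and $p$ maps it birationally onto
$Z$. Set $L=\bigotimes_i(\det\cS_i)^{n_i}$.

\begin{lemma}\label{L:diag}
The spaces $\Hom_B(U,\wh N/U')$, for $(U,U')\in Y\times Y$, form a
vector bundle $\cH$ of rank $D$. The maps $U\subset\wh N\to\wh N/U'$
define a section $s$ of $\cH$ whose zero scheme is the diagonal
$\Delta$. Furthermore, there is a line bundle $L'$ on $Y$ such that
\[ \det\cH^\vee\cong L\boxtimes L' \qquad\text{and}\qquad
   \omega_Y\cong L\otimes L' . \]
\end{lemma}
\begin{proof}
The bar complex that computes $\Ext_B(U,\wh N/U')$ is a complex of
vector bundles on $Y\times Y$. By Lemma~\ref{L:B}(d) it is exact in
degree one on every fiber, so the ranks of its first two differentials
have constant sum. Both ranks are lower semicontinuous, hence both are
constant. The kernel $\cH$ of the first differential is therefore a
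subbundle of the bundle of all linear maps $U\to\wh N/U'$. It follows
that the zero scheme of $s$ is the locus where $U\subset U'$, which is
$\Delta$.

Lemma~\ref{L:B}(a) and (\ref{E:inj}) show that $\cH$ restricts to
$\bigoplus_i(\cS_i^\vee)^{\oplus n_i}$ on $Y\times\{\wh M\}$. In
particular $\cH$ has rank $D$. Since $H^1(Y,\cO_Y)=0$, every line
bundle on $Y\times Y$ is an external product, and the same restriction
identifies the first factor of $\det\cH^\vee$ as $L$. Finally,
$\cH|_\Delta$ is the tangent bundle of $Y$.
\end{proof}

\subsection{The resolution of $\Omega$}

Let $J$ be the injective module with socle $E=(E_i)$, so that
$\Hom_A(C,J)=\Hom(C,E)$ naturally in $C$. The group $\bG$ acts on $J$,
and the identity map of $J$ corresponds to projections $J_i\to E_i$.
If $M'\in V$ is an $A$-module, then the identity map of $E$
corresponds to an embedding $M'\subset J$. In this way the variety of
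$A$-modules in $V$ is identified with the variety of submodules
$S\subset J$ for which all the maps $S_i\to E_i$ are bijective.

Consider the scheme of submodules $U\subset\wh J$ for which all the
maps $U_i\to E_i$ are bijective. Let $\wt\Omega$ be its connected
component through $\wh M$. This is a non-singular $\bG$-variety on
which the scalars act trivially, and restriction to $Q$ is a
projective equivariant morphism $\pi:\wt\Omega\to V$. By
Lemma~\ref{L:B}(c) we have
\[ \dim\wt\Omega=\dim\Hom_B(\wh M,\wh J/\wh M)
   =\dim\bG-\dim\End_A(M)=\dim\Omega . \]
The stabilizer of the point $\wh M$ is $\Aut(M)$. The orbit of this
point is therefore dense, and it maps isomorphically onto the orbit of
$M$. So $\pi$ is a resolution of singularities of $\Omega$.

\begin{lemma}\label{L:compare}
The space of covariants of type $\mu$ embeds in $H^0(Y,\bS_\mu\cS)$.
If $n_i\geq e_i$ for all $i$, then
$(H^k(\wt\Omega,\cO)\otimes\bS_\mu E)^\bG$ embeds in
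$H^k(Y,\bS_\mu\cS)$ for every $k$.
\end{lemma}
\begin{proof}
Let $P\to Y$ be the principal $\bG$-bundle of pairs $(U,\tau)$, where
$\tau$ consists of isomorphisms $U_i\to E_i$. Since $\bG$ is reductive
and $P\to Y$ is affine, we have
\[ (H^k(P,\cO)\otimes\bS_\mu E)^\bG=H^k(Y,\bS_\mu\cS) . \]
By Lemma~\ref{L:B}(a), $\tau$ determines a homomorphism $U\to\wh J$.
Its kernel $U'$ satisfies $U'|_Q=0$. By part (b), $U'$ embeds in
$\wh J'$ for some injective module $J'$, and then part (a) forces
$U'=0$. Since $P$ is connected, we obtain an equivariant morphism
$r:P\to\wt\Omega$. The composition $\pi r:P\to\Omega$ is dominant,
which proves the first statement.

If $n_i\geq e_i$ for all $i$, choose embeddings $E_i\subset\C^{n_i}$.
They give inclusions $\wh J\subset\wh I\subset\wh N$, so each point of
$\wt\Omega$ becomes a submodule of $\wh N$. Let
$\iota:\wh M\to\wh I$ be the resulting embedding. Then $\iota(\wh M)$
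is the limit of the graphs of $t\iota$ as $t\to\infty$, so it lies in
$Y$. Since $\wt\Omega$ is connected, all of its points lie in $Y$. The
bijections $U_i\to E_i$ lift the map $\wt\Omega\to Y$ to a section of
$r$. It follows that the equivariant map
$r^*:H^k(\wt\Omega,\cO)\to H^k(P,\cO)$ is injective.
\end{proof}

\section{A formula for multiplicities}\label{S:formula}

Let $\mu$ and $\lambda$ be as in Theorem~\ref{T:main}, and define
$\cV$, $\cW$, and $\epsilon$ as in section~\ref{S:schur}. By
(\ref{E:twist}) we have $\bS_\mu\cS=\cV\otimes L$. The following
proposition is the main step.

\begin{prop}\label{P:inj}
For every $k$, the cup product
\[ \epsilon:H^k(Y,\cV\otimes L)\to H^{k+D}(Y,\cW\otimes L) \]
is injective.
\end{prop}
\begin{proof}
The diagonal of $\Gr\times\Gr$ is the zero scheme of the tautological
section of $\bigoplus_i\cS_i^\vee\boxtimes\cQ_i$. Its structure sheaf
is resolved by the Koszul complex $\cK$, whose term in degree $-d$ is
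\[ \cK_d=\bigoplus_{|\nu|=d}\bS_\nu\cS\boxtimes\bS_{\nu'}\cQ^\vee . \]
Let $\cK_{\geq D}=[\,\cdots\to\cK_{D+1}\to\cK_D\,]$ be the quotient
complex. The identity map of $\cV$ is a section of
$\cV\boxtimes\cV^\vee$ over the diagonal. In the derived category it
defines morphisms
\begin{equation}\label{E:trunc}
 \cO\ \to\ (\cV\boxtimes\cV^\vee)\otimes\cK
    \ \to\ (\cV\boxtimes\cV^\vee)\otimes\cK_{\geq D} .
\end{equation}
The summand $(\cV^\vee\boxtimes\cW)[D]$ is a subcomplex of
$\cK_{\geq D}$. Every other summand of $\cK_{\geq D}$ has an index
$\nu$ with $|\nu|\geq|\lambda|$ and $\nu\neq\lambda$. By
Lemma~\ref{L:bott}, applied to the second factor, its tensor product
with $\cV\boxtimes\cV^\vee$ has no cohomology. The composition
(\ref{E:trunc}) therefore comes from an element of
\[ H^D\bigl(\Gr\times\Gr,\
   (\cV\otimes\cV^\vee)\boxtimes(\cV^\vee\otimes\cW)\bigr) . \]
By the same lemma, this element has the form $u\boxtimes\epsilon$,
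where $u$ is an endomorphism of $\cV$.

On $Y\times Y$, the Koszul complex $\cK'=\ext^\bullet\cH^\vee$ of the
section $s$ resolves $\cO_\Delta$ and has length $D$. The projection
to its last term is a morphism
\[ \delta:\cO_\Delta\to(L\boxtimes L')[D] . \]
Restriction of homomorphisms to $Q$ is a bundle map
$\cH\to\bigoplus_i\cS_i^\vee\boxtimes\cQ_i$ that sends $s$ to the
tautological section. Its dual induces a map of complexes
$(p\times p)^*\cK\to\cK'$, which is the identity in degree zero. On
the quotient complexes we obtain a map
$(p\times p)^*\cK_{\geq D}\to(L\boxtimes L')[D]$. Let
\begin{equation}\label{E:kappa}
 \kappa:\cV^\vee\boxtimes\cW\to L\boxtimes L'
\end{equation}
be its restriction to the summand indexed by $\lambda$.

Now pull (\ref{E:trunc}) back to $Y\times Y$ and compose with these
maps. The first arrow becomes the identity section of
$(\cV\boxtimes\cV^\vee)\otimes\cO_\Delta$. We conclude that $\delta$
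sends this section to $\kappa(u\boxtimes\epsilon)$. Write
$\cE=\cV\otimes L$ and tensor with $\cO\boxtimes L$. Since
$L\otimes L'=\omega_Y$, the conclusion says that the composition
\begin{equation}\label{E:comp}
 \cO\boxtimes\cE\ \longrightarrow\ \Delta_*\cE\
 \xrightarrow{\ \delta\ }\ (\cE\boxtimes\omega_Y)[D]
\end{equation}
factors through the morphism
$1\boxtimes\epsilon:\cO\boxtimes\cE\to\cO\boxtimes(\cW\otimes L)[D]$.

It remains to show that (\ref{E:comp}) induces isomorphisms on
cohomology. Because $Y$ is rational, we have $R\Gamma(Y,\cO)=\C$ and
$R\Gamma(Y,\omega_Y)[D]=\C$. The first arrow is restriction to the
diagonal, so it induces the identity map of $H^k(Y,\cE)$. The second
arrow is the tensor product of $\cE\boxtimes\cO$ with the twist
$\delta_0:\cO_\Delta\to(\cO\boxtimes\omega_Y)[D]$ of $\delta$. By the
projection formula, it is enough to check that the direct image of
$\delta_0$ under the first projection is an isomorphism
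$\cO_Y\to\cO_Y$.

Over a point $y\in Y$, the morphism $\delta_0$ restricts to the class
in $\Ext^D(\cO_y,\omega_Y)$ of a Koszul resolution of $\cO_y$. This
class is non-zero. By Serre duality it induces a non-zero map
$H^0(\cO_y)\to H^D(Y,\omega_Y)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We have
\begin{equation}\label{E:chain}
 \int_Zs_\lambda\ \leq\ m_\mu(\Omega)\ \leq\ \dim H^0(Y,\bS_\mu\cS)
 \ \leq\ \int_Yp^*s_\lambda\ =\ \int_Zs_\lambda .
\end{equation}
The first inequality is Proposition~\ref{P:lower} and the second is
Lemma~\ref{L:compare}. The third follows from Proposition~\ref{P:inj}
and Lemma~\ref{L:rank}. So equality holds throughout. In particular,
the covariants $f_{G^k}$ constructed in the proof of
Proposition~\ref{P:lower} form a basis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:rat}]
Only weights with $|\mu|=0$ can occur in $H^k(\wt\Omega,\cO)$. Given
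such a weight, choose all $n_i$ large. Since $\dim Y=D$,
Proposition~\ref{P:inj} gives $H^k(Y,\bS_\mu\cS)=0$ for $k>0$. By
Lemma~\ref{L:compare} we obtain $H^k(\wt\Omega,\cO)=0$ for $k>0$. The
same lemma and (\ref{E:chain}) show that no multiplicity of
$H^0(\wt\Omega,\cO)$ exceeds the corresponding multiplicity of its
subring $\C[\Omega]$. Thus $R\pi_*\cO_{\wt\Omega}=\cO_\Omega$.
\end{proof}

\begin{remark}
In the definition of $\cP$ one may require $K$ to lie in any class of
modules that contains $M$ and the injective modules, is closed under
direct sums and quotients, and has finitely many indecomposable
members. Lemma~\ref{L:B} then holds for modules $C$ and $C'$ in this
class, with the same proof. Theorem~\ref{T:main} and the first
statement of Corollary~\ref{C:rat} therefore also hold for the
preinjective representations of any quiver without oriented cycles.
\end{remark}

\section{Saturation}\label{S:sat}

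\subsection{Homomorphisms that respect general flags}

Keep $I$ fixed, but let $M$ be any $A$-module, and let $\lambda$ be
any sequence of partitions that fits, with $\dim M_i$ parts at the
vertex $i$. Let $h(M,\lambda)$ be the dimension of
$\Hom_A(M,I)\cap T_\lambda(F,G)$ for general
$(F,G)\in\Fl(M)\times\Fl(I)$. Its expected value is
\[ \chi(M,\lambda)=\sum_in_i\dim M_i-|\lambda| . \]
The {\em position\/} of a submodule $K\subset M$ relative to $F$ is
the set $\Pi$ of pairs $(i,j)$ for which
$K_i\cap F_{i,j}\neq K_i\cap F_{i,j-1}$. Let $\lambda_\Pi$ consist of
the parts $\lambda^i_j$ with $(i,j)\in\Pi$, and let $\lambda^\Pi$
consist of the other parts. Then
\begin{equation}\label{E:add}
 \chi(M,\lambda)=\chi(K,\lambda_\Pi)+\chi(M/K,\lambda^\Pi) .
\end{equation}
We call $K$ {\em negative\/} for $F$ if $\chi(K,\lambda_\Pi)<0$.

\begin{lemma}\label{L:schofield}
If $h(M,\lambda)>\chi(M,\lambda)$, then $M$ has a negative submodule
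for every flag $F\in\Fl(M)$.
\end{lemma}
\begin{proof}
We use induction on $\dim M$. The number
$|\lambda_\Pi|=\sum_{i,j}(\lambda^i_j-\lambda^i_{j+1})
\dim(K_i\cap F_{i,j})$ is upper semicontinuous in $(K,F)$. The flags
that admit a negative submodule therefore form a closed set, and it is
enough to show that this set is dense. Write $h=h(M,\lambda)$. If
$h=0$, then $M$ itself is negative. Assume that $h>0$.

Since $A$ has finite type, the variety of proper submodules
$K\subset M$ is a finite union of irreducible locally closed sets
$\Sigma$, on each of which the isomorphism class of $M/K$ is constant.
For such a set $\Sigma$ and a position $\Pi$, define
\begin{align*}
 R&=\{(K,F)\in\Sigma\times\Fl(M)\mid
      K\text{ has position }\Pi\text{ relative to }F\} ,\\
 \wt R&=\{(\phi,F,G)\mid \phi\in\Hom_A(M,I)\cap T_\lambda(F,G),\
      (\ker\phi,F)\in R\} .
\end{align*}
The variety $R$ is irreducible. Over a dense open subset of
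$\Fl(M)\times\Fl(I)$, the spaces $\Hom_A(M,I)\cap T_\lambda(F,G)$ form
a vector bundle of rank $h$. Choose $\Sigma$ and $\Pi$ so that $\wt R$
contains a dense open subset of this bundle. Then $\wt R$ dominates
$\Fl(M)\times\Fl(I)$, and
$\dim\wt R\geq\dim\Fl(M)+\dim\Fl(I)+h$.

The fiber of $\wt R\to R$ over $(K,F)$ consists of the pairs
$(\iota,G)$, where $\iota:M/K\to I$ is an injective homomorphism
contained in $T_{\lambda^\Pi}(F_{M/K},G)$. The group
$\prod_i\GL(I_i)$ is transitive on injective linear maps $M/K\to I$.
So for fixed $\iota$, the allowed flags $G$ form a set that is empty
or has codimension $|\lambda^\Pi|$. The fiber thus has dimension at
most $\dim\Fl(I)+\chi(M/K,\lambda^\Pi)$, and we obtain
\begin{equation}\label{E:dimcount}
 h-\chi(M/K,\lambda^\Pi)\ \leq\ \dim R-\dim\Fl(M) .
\end{equation}

We claim that the right side is at most $h(K,\lambda_\Pi)$, for every
$K\in\Sigma$. Fix $K$, and let $(F',G)\in\Fl(K)\times\Fl(I)$ be
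general. Since $\wt R$ dominates $\Fl(I)$, the flag $G$ occurs in a
point of $\wt R$, lying over some $K_1\in\Sigma$. Using an isomorphism
$M/K\cong M/K_1$, we obtain a flag $F''\in\Fl(M/K)$ and an injective
homomorphism $\iota:M/K\to I$ in $T_{\lambda^\Pi}(F'',G)$. Choose
$F\in\Fl(M)$ so that $K$ has position $\Pi$ and the induced flags are
$F'$ and $F''$.

The fiber of $R\to\Fl(M)$ over $F$ has dimension at least
$\dim R-\dim\Fl(M)$ at the point $K$. It lies both in the scheme of
submodules of $M$ and in a Schubert cell. Its tangent vectors at $K$
are therefore homomorphisms $\psi:K\to M/K$ that send each
$K_i\cap F_{i,j}$ into the image of $F_{i,j}$. The map
$\psi\mapsto\iota\psi$ embeds the space of such homomorphisms in
$\Hom_A(K,I)\cap T_{\lambda_\Pi}(F',G)$, which has dimension
$h(K,\lambda_\Pi)$. This proves the claim.

Together with (\ref{E:add}) and (\ref{E:dimcount}), the claim gives
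\[ h(K,\lambda_\Pi)-\chi(K,\lambda_\Pi)\ \geq\ h-\chi(M,\lambda)\ >\ 0
\]
for all $K\in\Sigma$. For each $(K,F)\in R$, the induction hypothesis
now provides a submodule of $K$ that is negative for the induced flag
and the sequence $\lambda_\Pi$. This submodule is also negative in
$M$. Since $R$ dominates $\Fl(M)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sat} (a) and (b)]
If $\lambda$ is given by (\ref{E:lambda}) and $K$ has position $\Pi$
relative to $F$, then $\chi(K,\lambda_\Pi)=\mu(K,F)$. In particular
$\chi(M,\lambda)=0$.

Assume that $m_\mu(\Omega)\neq0$. By Theorem~\ref{T:main} and
Proposition~\ref{P:lower}, $\lambda$ fits and the map
$\Hom_A(M,I)\to\Hom(M,I)/T_\lambda(F,G)$ is bijective for general
$(F,G)$. For any submodule $K$, restriction maps $\Hom(M,I)$ onto
$\Hom(K,I)$, and it maps $T_\lambda(F,G)$ into
$T_{\lambda_\Pi}(F_K,G)$. Therefore
$\Hom_A(K,I)\to\Hom(K,I)/T_{\lambda_\Pi}(F_K,G)$ is surjective.
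Comparing dimensions gives $\mu(K,F)\geq0$.

Conversely, assume that the inequalities hold. Take all $n_i$ equal to
a large integer $n$. If $i$ is not a sink, then $q_i\geq2n$. If $i$ is
a sink with $e_i>0$, then $q_i=n$ and the line $F_{i,1}$ is a
submodule, which implies that $\mu^i_{e_i}\geq0$. In both cases
$\lambda^i_1\leq q_i$, so $\lambda$ fits. Lemma~\ref{L:schofield} now
shows that $h(M,\lambda)=0$. By (\ref{E:det}), the covariant $f_G$ is
non-zero for general $G$. This proves (a). Part (b) follows, because
the criterion in (a) is the same for $\mu$ and $k\mu$.
\end{proof}

\subsection{Stretching}

Since $\C[\Omega]$ is a domain, the $k$-th power of a highest weight
vector is non-zero. So $m_\mu(\Omega)\neq0$ implies
$m_{k\mu}(\Omega)\neq0$.

\begin{proof}[Proof of Theorem~\ref{T:sat} (c)]
Assume that $m_\mu(\Omega)=1$. Then $H^0(Y,\cV\otimes L)\neq0$, so the
composition (\ref{E:comp}) is non-zero. The map $\kappa$ of
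(\ref{E:kappa}) is therefore non-zero. By evaluating it on a general
vector of $\cV^\vee$ over the first factor, we obtain a non-zero
section $g$ of $\cW^\vee\otimes L'$. A covariant $f$ of type $k\mu$
gives a section of
$\bS_{k\lambda}\cS^\vee\otimes L^k\subset(\cV\otimes L)^{\otimes k}$.
Thus $f\otimes g^{\otimes k}$ is a section of
\[ (\cV\otimes\cW^\vee\otimes\omega_Y)^{\otimes k}\ \subset\
   (\ext^DT_{\Gr}\otimes\omega_Y)^{\otimes k} . \]

Consider the incidence scheme
$\Theta=\{(y,H)\in Y\times\Fl(N)\mid p(y)\in X_\lambda(H)\}$. It is a
locally trivial bundle over $Y$ whose fiber is a Schubert variety, so
it is an irreducible projective variety. By Theorem~\ref{T:main}, the
projection $\Theta\to\Fl(N)$ is birational. It is therefore an
isomorphism over an open set $O\subset\Fl(N)$ whose complement has
codimension at least two.

Let $(y,H)$ be a point over $O$. Then $\Theta$ is smooth at $(y,H)$.
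The variety $\{(S,H)\mid S\in X_\lambda(H)\}$ is a locally trivial
bundle over both $\Gr$ and $\Fl(N)$, so it follows that $X_\lambda(H)$
is smooth at $p(y)$. Moreover, $p^{-1}(X_\lambda(H))$ is a reduced
point. Hence, if $\eta$ spans the top exterior power of the conormal
space of $X_\lambda(H)$ at $p(y)$, then $p^*\eta$ is a non-zero vector
in the fiber of $\omega_Y$. The formula
\[ \varphi_f(H)=
 \frac{\langle (f\otimes g^{\otimes k})(y),\ \eta^{\otimes k}\rangle}
      {(p^*\eta)^{\otimes k}} \]
thus defines a regular function on $O$. This function must be
constant.

At a general point of $\Theta$ we have $\eta=\alpha\otimes\beta$,
where $\alpha$ and $\beta$ are the highest weight vectors of general
flags in the fibers of $\cS$ and $\cQ$. The numerator is then
$\langle f(y),\alpha^{\otimes k}\rangle\langle g(y),\beta\rangle^k$.
It is non-zero if $f\neq0$, because the orbit of a highest weight
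vector spans an irreducible representation. So $f\mapsto\varphi_f$ is
an injective linear map to $\C$, and $m_{k\mu}(\Omega)\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sat} (d)]
Given Corollary~\ref{C:rat}, the argument is standard. Let
$\mathcal L$ be the equivariant line bundle on $\Fl(E)$ with
$H^0(\mathcal L^k)=\bS_{k\mu}E$, and consider the graded ring
\[ \Gamma=\Bigl(\C[\Omega]\otimes
   \bigoplus_{k\geq0}H^0(\Fl(E),\mathcal L^k)\Bigr)^{\bG} . \]
Its Hilbert function is $k\mapsto m_{k\mu}(\Omega)$. Both tensor
factors have rational singularities, so $\Gamma$ has rational
singularities by \cite{boutot}. It is therefore Cohen--Macaulay with
negative $a$-invariant \cite{flenner}. This implies that its Hilbert
function is a quasi-polynomial for all $k\geq0$.

The stabilizer of a point of $\Omega\times\Fl(E)$ is the group of
units of an algebra, so it is connected. At a semistable point it acts
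on the fiber of $\mathcal L$ by a character of finite order, hence
trivially. By Kempf's descent lemma \cite[Thm.~2.3]{dn}, $\mathcal L$
descends to an ample line bundle on $\Proj\Gamma$. The Hilbert
function thus agrees with a polynomial for large $k$, and so for all
$k\geq0$.
\end{proof}

\section{Examples}\label{S:ex}

\begin{example}
Let $Q=\{1\to2\}$ and $e=(1,1)$. If the map in $M$ is zero, then
$Z=\bP^{n_1}\times\bP^{n_2}$, and the integral in Theorem~\ref{T:main}
is non-zero only for $\mu=0$. Otherwise $\Omega$ is a line and $Z$ is
the graph of a linear projection from $\bP^{n_1+n_2}$ to $\bP^{n_2}$.
With $h_1$ and $h_2$ the two hyperplane classes, the identity
$\int_Zh_1^{n_1+k}h_2^{n_2-k}=1$ for $0\leq k\leq n_2$ says that there
is one monomial of degree $k$ in $\C[\Omega]$.
\end{example}

\begin{example}
Let $Q=\{1\to2\leftarrow3\}$ and $\Omega=V$. Let $\mu^1$ and $\mu^3$
be the highest weights of $\bS_\sigma E_1^\vee$ and
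$\bS_\tau E_3^\vee$, where $\sigma$ and $\tau$ are partitions, and let
$\mu^2=\rho$ be a partition. The Cauchy formula shows that $m_\mu(V)$
is the Littlewood--Richardson coefficient $c^\rho_{\sigma\tau}$. Every
such coefficient arises in this way.
\end{example}

The last two examples show that some finiteness hypothesis is needed.

\begin{example}
Let $Q$ have two arrows from vertex $1$ to vertex $2$, let $e=(1,2)$,
and let $M$ have dense orbit. For $\mu=((-1),(1,0))$ we have
$m_\mu(\Omega)=2$. Take $(n_1,n_2)=(0,1)$, so that
$\lambda=((1),(1,0))$ and $N_1\cong N_2\cong\C^3$. In suitable bases
the graphs are given by
\[ S_1=\langle(1,y,z)\rangle ,\qquad
   S_2=\langle(1,0,y),(0,1,z)\rangle . \]
Thus $Z$ is the graph of a linear isomorphism from $\Gr(1,3)$ to
$\Gr(2,3)$, and $\int_Zs_\lambda=1$. The inequality of
Proposition~\ref{P:lower} is strict in this case.
\end{example}

\begin{example}
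Let $Q$ have three arrows from vertex $1$ to vertex $2$, and let $M$
be the well-known representation given by a basis $M_1,M_2,M_3$ of the
skew-symmetric $3\times3$ matrices. For $\mu=((-1,-1,-1),(1,1,1))$,
the covariants of type $\mu$ are spanned by the coefficients of
$\det(\sum t_aM_a)$, all of which vanish on $\Omega$. On the other
hand, $\sum M_a\otimes T_a$ is invertible for general $2\times2$
matrices $T_a$. Hence $m_\mu(\Omega)=0$ and $m_{2\mu}(\Omega)\neq0$.
\end{example}

\end{document}
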